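\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathscr H}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\EE}{\mathcal E}
\newcommand{\JJ}{\mathcal J}
\newcommand{\BB}{\mathcal B}
\newcommand{\hh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\one}{\mathbf 1}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

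\title{\textbf{On the branching of polarons in the strong-coupling limit}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A strongly coupled polaron is commonly described by the Landau--Pekar equations, in which the phonons form a classical field. On the time scale $\alpha^2$, on which this field moves, the equations have been derived from the Fr\"ohlich model only for an electron that starts in the ground state of its potential well. We determine the limit $\alpha\to\infty$ on this time scale for general initial states of the electron, and we find that it is not given by the Landau--Pekar equations. The state splits into branches whose weights obey Born's rule. Each bound state of the initial well carries its own classical field. The continuous spectrum forms one more branch, in which the electron is neither captured nor self-trapped and the lattice oscillates freely. For generic initial fields this holds for every electron state and all times of order $\alpha^2$. We also show that the product structure is lost at times of order $\alpha$, so that the known time scale for general product states is optimal.
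\end{abstract}

\section{Introduction}

In strong-coupling units the Fr\"ohlich Hamiltonian of an electron in a polar crystal reads
\begin{equation}\label{ham}
 H=-\Delta+\alpha^{-2}N+\alpha^{-1}\phi(G).
\end{equation}
It is defined as a quadratic form in $\HH=L^2(\R^3)\otimes\FF$, where $\FF$ is the bosonic Fock space over $L^2=L^2(\R^3)$, with vacuum $\Omega$, number operator $N$ and fields $\phi(f)=a(f)+a^*(f)$. We represent phonons in position space, so that $G_x(y)=v(x-y)$ with $v(x)=(2\pi^3)^{-1/2}|x|^{-2}$ and $v*v=1/(2|x|)$.

For large $\alpha$ the phonons should behave classically. With the Weyl operators $W(f)=e^{a^*(f)-a(f)}$, the ansatz $\ph_t\otimes W(\alpha z_t)\Omega$ leads to the equations of Landau and Pekar \cite{LP},
\begin{equation}\label{LP}
 i\partial_t\ph=h_z\ph,\qquad i\alpha^2\partial_t z=z+f_\ph ,
\end{equation}
where
\[
 h_z=-\Delta+V_z,\qquad V_z=2v*\Rea z,\qquad f_\ph=v*|\ph|^2 .
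\]
The field $z$ moves in the slow time $\tau=t/\alpha^2$. The real test of \eqref{LP} is therefore a comparison with
\begin{equation}\label{product}
 \Psi_t=e^{-iHt}\big(\psi\otimes W(\alpha\zeta)\Omega\big)
\end{equation}
at times of order $\alpha^2$.

For general data $(\psi,\zeta)$ the approximation by product states is known for $t=o(\alpha)$, by the work of Frank and Schlein \cite{FS}, Frank and Gang \cite{FG1}, and Griesemer \cite{G}. Longer times were first reached in \cite{G}, where the minimizer of the Pekar functional is shown to be stable for $t=o(\alpha^2)$. Leopold, Rademacher, Schlein and Seiringer \cite{LRSS} obtained this time scale whenever $\psi$ is the ground state of $h_\zeta$. Times of order $\alpha^2$ were then treated in \cite{M} for the Pekar minimizer and in \cite{LMRSS} for ground states of $h_\zeta$; see also \cite{FRS}. All of these results beyond $t=o(\alpha)$ rest on the spectral gap above the ground state. They do not say what happens to a superposition of bound states, or to an electron that is not bound at all.

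This paper answers these questions. Let $\lambda_1(z)\le\lambda_2(z)\le\dots$ be the negative eigenvalues of $h_z$ and $\ph_j(z)$ the normalized eigenfunctions. For $j\ge1$ the \emph{$j$th branch} is the solution of
\begin{equation}\label{branch}
 i\dot z_j=z_j+f_{\ph_j(z_j)},\qquad z_j(0)=\zeta,
\end{equation}
where the dot stands for $d/d\tau$. It exists as long as $\lambda_j$ stays simple and negative. The \emph{free branch} is $z_0(\tau)=e^{-i\tau}\zeta$. Put $p_j=|\sprod{\ph_j(\zeta)}{\psi}|^2$ and $p_0=\|\one(h_\zeta>0)\psi\|^2$. We assume that $\zeta$ lies in a Banach space $X$ of fields that decay slightly faster than $|y|^{-3/2}$; it contains the Pekar field. We prove that for all $\zeta$ in a dense $G_\delta$ subset of $X$, for \emph{every} unit vector $\psi\in L^2$, every $\tau\ge0$ and every $w\in L^2$,
\begin{equation}\label{in:main}
 \lim_{\alpha\to\infty}\big\langle\Psi_{\alpha^2\tau},e^{i\phi(w)/\alpha}\Psi_{\alpha^2\tau}\big\rangle=\sum_{j\ge0}p_j\,e^{2i\Rea\sprod{w}{z_j(\tau)}} .
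\end{equation}
Thus the field becomes classical but \emph{random}: it equals $z_j(\tau)$ with probability $p_j$. On the $j$th branch the electron is in the state $\ph_j(z_j(\tau))$, and on the free branch it escapes. As soon as two of the $p_j$ are positive, no single classical field describes the phonons, and in particular \eqref{LP} does not.

The statement about the free branch holds for every $\zeta\in X$ and all $\tau$. The statement about any other branch holds as long as that branch exists. Genericity serves only to make all branches global and to exclude a zero eigenvalue. For $\zeta=0$ we find that an electron placed in the undisturbed crystal does not dig itself a well in times of order $\alpha^2$.

We also identify the time at which the branches separate. If $\gamma_t$ is the electron density matrix of \eqref{product} and $\ph_j=\ph_j(\zeta)$, then for $j,k\ge1$
\begin{equation}\label{in:deco}
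 \lim_{\alpha\to\infty}|\sprod{\ph_j}{\gamma_{s\alpha}\ph_k}|=\sqrt{p_jp_k}\,\exp\Big(-\frac{s^2}{2}\|f_{\ph_j}-f_{\ph_k}\|^2\Big).
\end{equation}
Hence the restriction to $t=o(\alpha)$ in \cite{FG1} and in \cite[Theorem 5.1]{G} cannot be relaxed.

The closest earlier result is \cite{LMRSS}, which gives \eqref{in:main} for $p_1=1$, with a rate of convergence. Its method can presumably be adapted to other isolated simple eigenvalues. Equation \eqref{branch} with $j=1$ appears, in one dimension, in \cite{FG2}. For finitely many slow variables and isolated bands, branching is familiar from Born--Oppenheimer theory \cite{Ha,ST}, whereas mean-field equations like \eqref{LP} produce a single averaged trajectory \cite{BS}.

The main new difficulty is the continuous spectrum. There is no gap, and the electron may create a field anywhere in space. A field of norm $r$ can bind the electron in a state with $\|f_\ph\|\sim r^{1/3}$, and the inequality $\dot r\le Cr^{1/3}$ does not keep $r$ at zero. We show that at \emph{positive} energy, approximate eigenfunctions satisfy the much better bound $\|f_\ph\|\le Cr\sqrt{\log(1/r)}$. This modulus satisfies Osgood's uniqueness criterion. We then carry out Osgood's argument directly for the quantum dynamics.

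Three limitations should be stated. We obtain no rate in \eqref{in:main}. We do not describe components that start in, or run into, a degenerate or zero eigenvalue. We also do not describe the macroscopic motion of the escaping electron, for which \cite{Er} suggests a linear Boltzmann equation.

Section~\ref{sec:av} contains an abstract averaging principle. In Section~\ref{sec:ch} we isolate the property of a branch that makes it stable, and we verify it for all branches. Stability under the Fr\"ohlich dynamics is proved in Section~\ref{sec:st}. Section~\ref{sec:gen} contains our main result, Theorem~\ref{main}, and the proof of \eqref{in:deco}. The generic global existence of the branches is shown in Section~\ref{sec:all}.

We write $\br x=(1+|x|^2)^{1/2}$, $Q_m=m+[0,1)^3$ for $m\in\Z^3$, and
\[
 \eps=\alpha^{-2},\qquad \NN=\eps N,\qquad \NN_z=W(\alpha z)\,\NN\, W(\alpha z)^* .
\]
A bounded family $\Psi_\alpha\in\HH$ is \emph{concentrated at $z$} if $\one(\NN_z>\delta)\Psi_\alpha\to0$ as $\alpha\to\infty$ for every $\delta>0$. Sobolev norms of vectors in $\HH=L^2(\R^3;\FF)$ refer to the electron variable, and $f_\Psi=v*\|\Psi(\cdot)\|^2$ for vector-valued $\Psi$. Constants do not depend on $\alpha\ge1$.

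\section{An averaging principle}\label{sec:av}

We shall follow observables whose time derivatives are not small but oscillate rapidly. In this section their time integrals are estimated in terms of a stationary problem. The idea of solving a commutator equation only approximately comes from adiabatic theorems without gap \cite{AE}; see also \cite{FiSo}.

For each $\alpha\ge1$ let $Y$, $Z(\tau)$ and $D(\tau)$, $\tau\in[0,T]$, be bounded self-adjoint operators with $0\le Y\le 1$ and $0\le Z(\tau)\le1$. We assume:
\begin{itemize}
\item[(A1)] $Z$ is $C^1$ in norm, $\dot Z$ and $D$ are bounded uniformly in $\alpha$ and $\tau$, and $D$ is norm continuous in $\tau$ uniformly in $\alpha$.
\item[(A2)] For each $\tau$, $\|[Y,Z(\tau)]\|+\|[Y,D(\tau)]\|\to0$ as $\alpha\to\infty$.
\end{itemize}
A \emph{quasimode} at time $\tau$ with values $s,y\in[0,1]$ is a sequence of unit vectors $\Phi_n$, together with parameters $\alpha_n\to\infty$, such that $(Z(\tau)-s)\Phi_n\to0$ and $(Y-y)\Phi_n\to0$.

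\begin{prop}\label{av}
Suppose that $\limsup_n|\sprod{\Phi_n}{D(\tau)\Phi_n}|\le\kappa$ for every $\tau$ and every quasimode at time $\tau$. Then
\[
 \Big|\int_0^\tau\sprod{\Xi}{D\,\Xi}\,d\tau'\Big|\le\kappa T+o(1)\qquad(\alpha\to\infty),
\]
uniformly in $\tau\in[0,T]$ and in all $C^1$ curves $\Xi$ with $\|\Xi\|\le1$ and $i\eps Z\dot\Xi=\Xi$.
\end{prop}

\begin{proof}
Fix $\delta>0$ and a time $\tau_0$, at which all operators are evaluated for now. There is an $M$ such that
\begin{equation}\label{av1}
 D+M(Z-s)^2+M(Y-y)^2\ge-\kappa-\delta\qquad\text{for all }s,y\in[-1,2],\ \alpha\ge M .
\end{equation}
Otherwise, unit vectors violating \eqref{av1} for $M\to\infty$ would contain a quasimode that contradicts the hypothesis.

Choose $\eta<1$ with $2M\eta^2\le\delta$, and a real $\chi\in C_c^\infty(-\eta,\eta)$ with $\int\chi^2=1$. Multiply \eqref{av1} by $\chi(Z-s)\chi(Y-y)$ from the right and by its adjoint from the left, and integrate over $s$ and $y$. By (A2) and the Fourier representation of $\chi$, the commutators of $\chi(Y-y)$ and $Y$ with $D$, $Z$ and $\chi(Z-s)$ tend to zero uniformly in $s,y$. For large $\alpha$ we obtain
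\[
 -\kappa-3\delta\le\int\chi(Z-s)D\chi(Z-s)\,ds=\int\nu(t)e^{itZ}De^{-itZ}dt=D+i[Z,B].
\]
Here $\nu=|\hat\chi|^2/2\pi$ is a rapidly decreasing probability density, and
\[
 B=\int\nu(t)\int_0^te^{it'Z}De^{-it'Z}dt'\,dt
\]
is bounded uniformly in $\alpha$. With this fixed $B$, (A1) gives $D(\tau)+i[Z(\tau),B]\ge-\kappa-4\delta$ in a neighborhood of $\tau_0$ that does not depend on $\alpha$. The equation for $\Xi$ implies
\[
 \sprod{\Xi}{i[Z,B]\Xi}=-\eps\frac{d}{d\tau}\sprod{Z\Xi}{BZ\Xi}+O(\eps),
\]
so the integral of this term over any interval is $O(\eps)$. Covering $[0,T]$ by finitely many such neighborhoods gives the lower bound. The upper bound follows by replacing $D$ with $-D$.
\end{proof}

\section{Channels for the polaron}\label{sec:ch}

This section concerns Schr\"odinger operators only. We use throughout that $\sprod{u}{V_zu}=2\Rea\sprod{f_u}{z}$ and that, by the inequalities of Sobolev and Hardy--Littlewood--Sobolev,
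\begin{equation}\label{basic}
 \|V_z\|_6+\|\nabla V_z\|\le C\|z\|,\quad \|V_zu\|\le C\|z\|\|u\|_{H^1},\quad \|v*(u_1u_2)\|\le C\|u_1\|\|u_2\|_{H^1}.
\end{equation}
For $z\in L^2$ the operator $h_z$ has domain $H^2$ and essential spectrum $[0,\infty)$. From now on $\lambda_j(z)\le0$ denotes its $j$th min-max value, which is continuous in $z$.

Let $O_j\subset L^2$ be the open set where $\lambda_j(z)$ is a simple negative eigenvalue. Locally in $O_j$, a real normalized eigenfunction $\ph_j(z)\in H^2$ depends smoothly on $z$. Hence \eqref{branch} has a unique maximal solution in $O_j$ for each $\zeta\in O_j$. For $\ph=\ph_j(z)$ we have $\|f_\ph\|^2\le\|\nabla\ph\|$ by Hardy's inequality, and $\|\nabla\ph\|^2\le2\|z\|\|f_\ph\|$. Thus $\|f_\ph\|\le C\|z\|^{1/3}$. It follows that $z_j$ and $\dot z_j$ are bounded on bounded time intervals, uniformly in $j$. A branch can therefore end only by converging to a point outside $O_j$.

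A \emph{channel} on $[0,T]$ consists of $C^1$ curves $z(\tau)\in L^2$, $f(\tau)\in L^2(\R^3;\R)$, $\lambda(\tau)\in\R$, and a bounded open interval $I$, with two properties. First,
\begin{equation}\label{ch1}
 i\dot z=z+f,\qquad \dot\lambda=2\Rea\sprod{f}{\dot z}.
\end{equation}
Second, there are $C_0\ge1$ and $r_0\in(0,1/3]$, and for each $r\in(0,r_0]$ a constant $C_r$, such that
\begin{equation}\label{ch2}
 \big\|f_u-\|u\|^2f\big\|\le\omega(r)\|u\|^2+C_r\|(h_{z+\xi}-\lambda-E)u\|_{H^{-1}}^2,\qquad \omega(r):=C_0\,r\log\frac1r,
\end{equation}
for all $\tau\in[0,T]$, $u\in H^1$, $E\in I$ and $\|\xi\|\le r$. We set $\omega(0)=0$.

In words, every almost stationary state in the energy window exerts nearly the force $f$ on the lattice, even after a perturbation of the field. By summing over components, \eqref{ch2} extends to functions $u$ with values in a Hilbert space.

\begin{prop}\label{bound}
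If $z_j$ exists on $[0,T]$, then $z=z_j$, $f=f_{\ph_j(z_j)}$, $\lambda=\lambda_j(z_j)$ and a small interval $I\ni0$ form a channel.
\end{prop}

\begin{proof}
The second equation in \eqref{ch1} is the Feynman--Hellmann formula. Let $I=(-a,a)$, where $2a$ is the minimum over $[0,T]$ of the distance from $\lambda$ to the rest of the spectrum. Let $d=\|(h_{z+\xi}-\lambda-E)u\|_{H^{-1}}$, and let $u^\perp$ be the part of $u$ orthogonal to $\ph_j(z)$. Then
\[
 \|u^\perp\|_{H^1}\le C\|(h_z-\lambda-E)u\|_{H^{-1}}\le C(d+r\|u\|).
\]
By \eqref{basic} the left side of \eqref{ch2} is at most $C\|u\|\|u^\perp\|_{H^1}\le Cr\|u\|^2+Cd^2/r$.
\end{proof}

We turn to the free branch. Fix any $\sigma\in(3/2,2)$ and let
\[
 X=\big\{z\in L^2:\ \br m^\sigma\|z\|_{L^2(Q_m)}\to0\text{ as }|m|\to\infty\big\},\qquad \|z\|_X=\sup_m\br m^\sigma\|z\|_{L^2(Q_m)} .
\]
The following estimate is the key to the continuous spectrum. Its proof uses the Morawetz multiplier in the manner of Perthame and Vega \cite{PV}, but with all centers at once.

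\begin{lemma}\label{morawetz}
Let $\zeta\in X$ and $0<E_1<E_2$. There are $C$ and $r_0\in(0,1/3]$ with the following property. If $\tau\in\R$, $E\in[E_1,E_2]$, $0<r\le r_0$, $\|\xi\|\le r$, and $u\in H^2$ is a unit vector with $\|(h_{e^{-i\tau}\zeta+\xi}-E)u\|\le r^2$, then
\[
 \|f_u\|^2\le Cr^2\log(1/r).
\]
\end{lemma}

\begin{proof}
Let $V=V_{e^{-i\tau}\zeta}$, $U=V+V_\xi$ and $w=(-\Delta+U-E)u$. Define
\[
 d\mu=(|u|^2+|\nabla u|^2)\,dx,\qquad M(L)=\mu(B_L(0)),\qquad \EE=r^2+\int|\nabla V_\xi||u|^2 .
\]
Then $\mu(\R^3)\le C$, and by Sobolev's inequality
\begin{equation}\label{cube}
 \int_{Q_m}|F||u|^2\le C\|F\|_{L^2(Q_m)}\,\mu(Q_m)
\end{equation}
for any function $F$. By Lemma~\ref{decay}, $\|\nabla V\|_{L^2(Q_m)}\le C\br m^{-3/2}$. All bounds below are uniform in $\tau$, because $V=\cos\tau\,V_\zeta+\sin\tau\,V_{-i\zeta}$.

\emph{Step 1: the multiplier estimate.} For $y\in\R^3$ and $L\ge1$ let $a(x)=(L^2+|x-y|^2)^{1/2}$ and $k=L^2/a^3$. Then
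\[
 D^2a\ge k,\qquad -\Delta^2a=15L^4/a^7\ge-\Delta k,\qquad |\nabla a|\le\min(1,|x-y|/L).
\]
Integration by parts gives
\begin{align*}
 2\int\nabla\bar u\cdot D^2a\,\nabla u-\frac12\int\Delta^2a\,|u|^2&=\int\nabla a\cdot\nabla U\,|u|^2+\Rea\sprod{w}{2\nabla a\cdot\nabla u+(\Delta a)u},\\
 E\int k|u|^2&=\int k|\nabla u|^2-\frac12\int\Delta k\,|u|^2+\int kU|u|^2-\Rea\sprod{w}{ku}.
\end{align*}
The terms with $w$ are $O(r^2)$, uniformly in $y$ and $L$. Since $E\ge E_1$, it follows that
\[
 \int k\,d\mu\le C\Big(\EE+\int|\nabla a||\nabla V||u|^2+\int k|U||u|^2\Big).
\]
We apply \eqref{cube} to the last two integrals, noting that $k\le1/L$ and that $k$ varies by a bounded factor on each cube. If $R$ is large and $r_0$ is small, then $\|U\|_{L^2(Q_m)}$ is small on all cubes not contained in $B_R(0)$. The contribution of these cubes to the last integral can be absorbed on the left. As $k\ge1/(3L)$ on $B_L(y)$, we obtain
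\begin{equation}\label{mor}
 \mu(B_L(y))\le C\Big(L\EE+M(R)+\int\min(L,\br{x-y})\br x^{-3/2}d\mu\Big)
\end{equation}
for all large $R$, with $C$ independent of $R$.

\emph{Step 2: the tail of $V$.} Let $S=\sup_{L\ge R}M(L)/(L\EE+M(R))$, which is finite. For $y=0$ and $R_l=2^lR$, the integral in \eqref{mor} is at most
\[
 M(R)+CS\sum_{l\ge1}\min(L,R_l)R_l^{-3/2}\big(R_l\EE+M(R)\big)\le M(R)+CSR^{-1/2}\big(L\EE+M(R)\big).
\]
Hence $S\le C+CR^{-1/2}S$. We fix $R$ so large that this implies
\begin{equation}\label{mor2}
 M(L)\le C\big(L\EE+M(R)\big)\qquad(L\ge1).
\end{equation}

\emph{Step 3: the compact region.} For each $\delta>0$ there is a $C_\delta$ such that
\[
 \|u'\|_{H^1(B_R(0))}\le\delta\|u'\|+C_\delta\|(-\Delta+V-E)u'\|
\]
for all $u'\in H^2$, all $\tau$, and all $E\in[E_1,E_2]$. Otherwise a normalized sequence of counterexamples would be bounded in $H^2$. By Rellich's theorem it would have a nonzero weak limit point. This would be an eigenfunction with positive eigenvalue, which Lemma~\ref{decay} excludes.

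Take for $u'$ the function $u$, cut off smoothly between the radii $L\ge R$ and $2L$. Then
\[
 M(R)^{1/2}\le C\big(\delta+C_\delta(L^{-1}+r)\big)M(2L)^{1/2}+C_\delta r^2 .
\]
We insert \eqref{mor2} and choose first $\delta$ small, then $L$ large, then $r_0$ small. The result is $M(R)\le C\EE$.

\emph{Step 4: closing the estimate.} Now \eqref{mor2} gives $M(L)\le CL\EE$ for all $L\ge1$, and hence $\int\br x^{-3/2}d\mu\le C\EE$. By \eqref{mor},
\[
 \mu(B_L(y))\le CL\EE\qquad\text{for all }y\in\R^3,\ L\ge1 .
\]
Together with \eqref{cube} and \eqref{basic} this yields
\[
 \EE\le r^2+Cr\Big(\sum_m\mu(Q_m)^2\Big)^{1/2}\le r^2+Cr\EE^{1/2},
\]
so $\EE\le Cr^2$. Finally we decompose into dyadic shells, using Sobolev's inequality on the innermost ball:
\[
 2\|f_u\|^2\le\sup_y\int\frac{|u(x)|^2}{|x-y|}\,dx\le C\sum_{l\ge0}2^{-l}\min(1,2^lr^2)\le Cr^2\log(1/r).\qedhere
\]
\end{proof}

\begin{prop}\label{free}
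If $\zeta\in X$ and $0<E_1<E_2$, then $z=e^{-i\tau}\zeta$, $f=0$, $\lambda=0$ and $I=(E_1,E_2)$ form a channel on every interval $[0,T]$.
\end{prop}

\begin{proof}
Write $u=u_1+u_2$ with $u_1=\one(|h_{z+\xi}-E|\le r^2)u$. Then $\|u_2\|_{H^1}\le Cr^{-2}\|(h_{z+\xi}-E)u\|_{H^{-1}}$. Since $0\le f_u\le2f_{u_1}+2f_{u_2}$, inequality \eqref{ch2} follows from Lemma~\ref{morawetz} for $u_1$ and from \eqref{basic} for $u_2$.
\end{proof}

\section{Stability of channels}\label{sec:st}

We fix a channel and pass to the frame that moves with $z(\tau)$. Let $\|\Psi\|_\pm=\|(1-\Delta+\NN)^{\pm1/2}\Psi\|$ be the norms of the form domain $\QQ$ of $H$ and of its dual $\QQ'$. The operators $W(\alpha z)$ are bounded on both spaces, uniformly in $\alpha$ and for bounded $z$. Define
\[
 K(\tau)=h_z-\lambda+\NN+A+A^*,\qquad A=\alpha^{-1}a(G-f).
\]
By Lemma~\ref{forms} we can fix $c$ so that $K+c\ge1$, $I\subset(1-c,\infty)$, and $K+c$ is comparable to $1-\Delta+\NN$. Let
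\[
 Z(\tau)=(K(\tau)+c)^{-1},\qquad Y=(1+\NN)^{-1}.
\]
Then $Z:\QQ'\to\QQ$ is uniformly bounded and
\begin{equation}\label{Kdot}
 \dot Z=-Z\dot KZ,\qquad \dot K=V_{\dot z}-2\Rea\sprod{f}{\dot z}-\alpha^{-1}\phi(\dot f).
\end{equation}
As maps $\QQ\to\QQ'$, the operators $A$, $K$ and $\dot K$ are bounded and continuous in $\tau$, uniformly in $\alpha$.

On $\QQ$ we have
\begin{align*}
 W(\alpha z)^*HW(\alpha z)&=h_z+\NN+\alpha^{-1}\phi(G+z)+\|z\|^2,\\
 i\eps\,\partial_\tau W(\alpha z)^*&=\big(-\alpha^{-1}\phi(i\dot z)+\text{a real number}\big)W(\alpha z)^*.
\end{align*}
By \eqref{ch1} there is therefore a real phase $\varsigma(\tau)$ such that, for $\Psi\in D(H)$,
\begin{equation}\label{Xi}
 \Xi(\tau)=e^{i\varsigma(\tau)}W(\alpha z(\tau))^*e^{-i\alpha^2\tau H}\Psi\qquad\text{solves}\qquad i\eps\dot\Xi=(K+c)\Xi .
\end{equation}
This is the equation in Proposition~\ref{av}. The conclusion of that proposition extends to all $\Psi\in\HH$ with $\|\Psi\|\le1$ by density.

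The next lemma carries \eqref{ch2} over to the quantized field. The reduction to finitely many modes and to coherent states follows Lieb and Thomas \cite{LT}.

\begin{lemma}\label{transfer}
Let $\Phi_n$ be a quasimode at time $\tau$ with values $s=(E+c)^{-1}$ and $y=(1+\beta)^{-1}$. Suppose that $\sqrt\beta<r_0$ and $\dist(E,\R\setminus I)>\beta+2\|f\|\sqrt\beta$. Then there are $\eta_n\to0$ and vectors $\Psi_n=\one(|\NN-\beta|\le\eta_n)\Psi_n$ with $\|\Psi_n-s^{-1}Z\Phi_n\|_+\to0$ such that
\[
 \limsup_n\|f_{\Psi_n}-f\|\le\omega(\sqrt\beta),\qquad \limsup_n|\sprod{\Psi_n}{A\Psi_n}|\le\sqrt\beta\,\omega(\sqrt\beta).
\]
\end{lemma}

\begin{proof}
Let $\theta\in C_c^\infty(-1,1)$ equal $1$ near $0$, and let $\theta_n=\theta((\NN-\beta)/\eta_n)$. We let $\eta_n\to0$ so slowly that $(1-\theta_n)\Phi_n\to0$ and $\alpha_n^2\eta_n\to\infty$. Put $\Psi_n=s^{-1}\theta_nZ\Phi_n$. By Lemma~\ref{forms}(c), $\Psi_n-s^{-1}Z\Phi_n\to0$ in $\QQ$. So $\Psi_n$ is bounded in $\QQ$ and $\|\Psi_n\|\to1$. Moreover $(K-E)Z\Phi_n=(1-Z/s)\Phi_n\to0$, and hence $(K-E)\Psi_n\to0$ in $\QQ'$. Since $\NN$ is bounded on these vectors, the convergence holds in $H^{-1}$.

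Fix $\delta\in(0,1)$. Below, $o(1)$ refers to $n\to\infty$ at fixed $\delta$, and $C$ does not depend on $\delta$. Choose a real $\vartheta\in C_c^\infty((-1,1)^3)$ with $\sum_{m\in\Z^3}\vartheta(x-m)^2=1$, and let $\Psi^m=\vartheta(\delta x-m)\Psi_n$. The cutoffs commute with every term of $K$ except $\Delta$. Hence
\begin{equation}\label{loc}
 \sum_m\|\Psi^m\|_{H^1}^2\le C,\qquad \sum_m\|(K-E)\Psi^m\|_{H^{-1}}^2\le C\delta^2+o(1).
\end{equation}

Let $\Pi$ project onto phonon momenta $|k|\le\Lambda$, with $\Lambda\ge\delta^{-4}$ so large that $\|(1-\Pi)f\|\le\delta$. The map $x\mapsto\Pi G_x\in L^2$ is continuous and covariant under translations. So there are subspaces $\hh_m\subset\operatorname{Ran}\Pi$ containing $\Pi f$, all of the same finite dimension, whose projections $\Pi_m$ satisfy $\|(\Pi-\Pi_m)G_x\|\le\delta$ on the support of $\vartheta(\delta x-m)$. Let $A_m=\alpha^{-1}a(\Pi_m(G-f))$. By Lemma~\ref{FSlemma},
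\begin{equation}\label{modes}
 \|(A-A_m)\Psi^m\|_{H^{-1}}+\|(A-A_m)^*\Psi^m\|_{H^{-1}}\le C\delta\|\Psi^m\|_{H^1}.
\end{equation}

Let $u=u_m(\xi)\in H^1(\R^3;\FF(\hh_m^\perp))$, $\xi\in\hh_m$, be the coherent state transform of $\Psi^m$ from Lemma~\ref{coherent}. The transform is isometric in each electronic Sobolev norm. It turns $A_m$ into multiplication by $(v*\xi)(x)-\sprod f\xi$, and $A_m^*$ into the complex conjugate. The error in this replacement is $o(1)$ in operator norm, uniformly in $m$. Also $\|(\NN-\beta)\Psi^m\|\le\eta_n\|\Psi^m\|$. With $E(\xi)=E-\beta+2\Rea\sprod f\xi$, we deduce from \eqref{loc} and \eqref{modes} that
\begin{gather*}
 \sum_m\int\|(h_{z+\xi}-\lambda-E(\xi))u\|_{H^{-1}}^2\,d\xi\le C\delta^2+o(1),\\
 \sprod{\Psi_n}{A\Psi_n}=\sum_m\int\big\langle f_u-\|u\|^2f,\xi\big\rangle\,d\xi+O(\delta)+o(1).
\end{gather*}
By isometry we also have
\[
 f_{\Psi_n}-\|\Psi_n\|^2f=\sum_m\int\big(f_u-\|u\|^2f\big)\,d\xi .
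\]

Take $r\in(\sqrt\beta,r_0]$ so close to $\sqrt\beta$ that $E(\xi)\in I$ for $\|\xi\|\le r$. Since $\|f_u\|\le C\|u\|_{H^1}^2$, the region $\|\xi\|>r$ contributes $o(1)$ to the last two sums; this is Lemma~\ref{coherent} applied to $\Psi^m$ and $\nabla\Psi^m$. In the region $\|\xi\|\le r$ we use \eqref{ch2}. The two upper limits in the lemma are thus at most $\omega(r)+CC_r\delta^2$ and $r\omega(r)+CC_r\delta^2+C\delta$, respectively. Let $\delta\to0$ and then $r\downarrow\sqrt\beta$.
\end{proof}

We can now show that a state which starts in a channel stays in it.

\begin{theorem}\label{stable}
Let $(z,f,\lambda,I)$ be a channel on $[0,T]$ and let $J\subset I$ be compact. Suppose that $\|\Psi_\alpha\|\le1$, that $\Psi_\alpha$ is concentrated at $z(0)$, and that $\one(h_{z(0)}-\lambda(0)\notin J)\Psi_\alpha\to0$. Let $\Psi_\alpha(\tau)=e^{-i\alpha^2\tau H}\Psi_\alpha$. Then, uniformly in $\tau\in[0,T]$, the family $\Psi_\alpha(\tau)$ is concentrated at $z(\tau)$ and
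\[
 \one\big(h_{z(\tau)}-\lambda(\tau)\notin I\big)\Psi_\alpha(\tau)\to0 .
\]
If $f=0$, then also $\int_0^T\|\one(|x|\le R)\Psi_\alpha(\tau)\|^2d\tau\to0$ for every $R$.
\end{theorem}

\begin{proof}
Define $\Xi(\tau)$ by \eqref{Xi} with $\Psi=\Psi_\alpha$. Choose $\chi\in C_c^\infty(I;[0,1])$ with $\chi=1$ on $J$, and write $\chi(K)=F(Z)$ with $F\in C_c^\infty(0,\infty)$.

We first compare $K$ with $h_z-\lambda$. Let $Z_0=(h_z-\lambda+c)^{-1}$, which commutes with $\NN$. The resolvent identity and Lemma~\ref{forms}(a) give $\|(Z-Z_0)\one(\NN\le\delta)\|\le C(\delta+\eps)^{1/2}$ for $\delta\le1$. Approximating $F$ by polynomials, we conclude that
\begin{equation}\label{compare}
 \big(\chi(K)-\chi(h_z-\lambda)\big)\Phi_\alpha\to0\quad\text{if $\Phi_\alpha$ is concentrated at }0,
\end{equation}
uniformly in $\tau$.

\emph{The Lyapunov operator.} Let $\kappa>0$. Take $\beta_0>0$ so small that $\omega(\sqrt{\beta_0})\le\kappa$ and that Lemma~\ref{transfer} applies to all $\beta\le\beta_0$, all $E\in\supp\chi$ and all $\tau$. The function $1/(\sqrt\beta\,\omega(\sqrt\beta))$ is not integrable at $0$. So there is a smooth $g:[0,\infty)\to[0,1]$, equal to $1$ near $0$ and to $0$ on $[\beta_0,\infty)$, with
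\begin{equation}\label{osgood}
 |g'(\beta)|\sqrt\beta\,\omega(\sqrt\beta)\le\kappa\qquad(0\le\beta\le\beta_0).
\end{equation}
Let $L(\tau)=F(Z)g(\NN)F(Z)$ and $g_\eps(\beta)=(g(\beta+\eps)-g(\beta))/\eps$. By \eqref{Xi} and Lemma~\ref{forms}(c), $\frac{d}{d\tau}\sprod\Xi{L\Xi}=\sprod\Xi{D\Xi}$ with
\[
 D=F(Z)\,i\big(g_\eps(\NN)A-A^*g_\eps(\NN)\big)F(Z)+\big(\partial_\tau F(Z)\big)g(\NN)F(Z)+F(Z)g(\NN)\big(\partial_\tau F(Z)\big),
\]
where
\begin{equation}\label{duhamel}
 \partial_\tau F(Z)=\frac{i}{2\pi}\int\hat F(t)\int_0^te^{it'Z}\dot Ze^{i(t-t')Z}dt'\,dt .
\end{equation}
We have $F(Z)=ZF_1(Z)$ with $F_1\in C_c^\infty(0,\infty)$, so $F(Z)$ maps $\HH$ boundedly into $\QQ$. With \eqref{Kdot} and \eqref{duhamel} this gives (A1). Assumption (A2) follows from Lemma~\ref{forms}(c), since the commutator of $Y$ with each factor of $D$ is $O(\eps)$.

\emph{The derivative on quasimodes.} Let $\Phi_n$ be a quasimode with values $s$ and $y=(1+\beta)^{-1}$, where $0\le\beta\le\infty$. If $F(s)=0$ or $\beta>\beta_0$, then $g(\NN)F(Z)\Phi_n\to0$ and $g_\eps(\NN)F(Z)\Phi_n\to0$. Since $g_\eps$ vanishes beyond $\beta_0$, Lemma~\ref{forms}(a) then shows that $\sprod{\Phi_n}{D\Phi_n}\to0$.

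In the remaining case let $\Psi_n$ be as in Lemma~\ref{transfer}. Then $F(Z)\Phi_n-F(s)\Psi_n\to0$ in $\QQ$. By \eqref{duhamel} and \eqref{Kdot},
\[
 \sprod{\Phi_n}{(\partial_\tau F(Z))\Phi_n}=F'(s)\sprod{\Phi_n}{\dot Z\Phi_n}+o(1)=-s^2F'(s)\sprod{\Psi_n}{\dot K\Psi_n}+o(1).
\]
Therefore
\[
 \sprod{\Phi_n}{D\Phi_n}=-2F(s)^2g'(\beta)\Ima\sprod{\Psi_n}{A\Psi_n}-2s^2F(s)F'(s)g(\beta)\sprod{\Psi_n}{\dot K\Psi_n}+o(1).
\]
By \eqref{Kdot}, $|\sprod{\Psi_n}{\dot K\Psi_n}|\le2\|\dot z\|\|f_{\Psi_n}-f\|+2\|\dot f\|\sqrt\beta+o(1)$. Lemma~\ref{transfer}, \eqref{osgood} and $\sqrt\beta\le\omega(\sqrt\beta)\le\kappa$ now give
\[
 \limsup_n|\sprod{\Phi_n}{D\Phi_n}|\le C\kappa,
\]
where $C$ does not depend on $\kappa$, $\beta_0$ or $g$.

\emph{Conclusion.} Consider
\[
 \|\Xi\|^2-\sprod\Xi{L\Xi}=\sprod{\Xi}{(1-\chi(K)^2)\Xi}+\sprod{\chi(K)\Xi}{(1-g(\NN))\chi(K)\Xi}.
\]
At $\tau=0$ this tends to zero, by \eqref{compare} and the hypotheses. By Proposition~\ref{av} it is at most $C\kappa T+o(1)$ on $[0,T]$. It dominates
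\[
 \|(1-\chi(K))\Xi\|^2+\|\one(\NN>\beta_0)\chi(K)\Xi\|^2 .
\]
Since $\kappa$ and $\beta_0$ are arbitrarily small, $\Xi(\tau)$ is concentrated at $0$ and $(1-\chi(K))\Xi(\tau)\to0$, uniformly in $\tau$. With \eqref{compare} this proves the first assertion.

Now let $f=0$. Pick a nonzero $w\in C_c^\infty$ with $w\ge0$, so that $V_w$ is bounded, continuous and strictly positive. We apply Proposition~\ref{av} to $D=F(Z)g(\NN)V_wF(Z)$. By Lemma~\ref{transfer}, its expectation in any quasimode is at most $2\|w\|\kappa+o(1)$. By the first part, $\sprod\Xi{D\Xi}-\sprod\Xi{V_w\Xi}\to0$ uniformly in $\tau$. Hence $\int_0^T\sprod\Xi{V_w\Xi}d\tau\to0$.
\end{proof}

\section{General initial states}\label{sec:gen}

Let $\zeta\in X$ and $T>0$. Let $\JJ$ consist of $0$ and all $j\ge1$ for which $\zeta\in O_j$ and $z_j$ exists on $[0,T]$. Put $P_0=\one(h_\zeta>0)$. For $j\ge1$ let $P_j(\tau)$ be the projection onto $\ph_j(z_j(\tau))$, and let $P_j=P_j(0)$.

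The initial states below need not be products. They may contain $o(\alpha^2)$ phonons outside the coherent state, and they may have infinite energy.

\begin{theorem}\label{main}
Let $\Psi_\alpha$ be unit vectors concentrated at $\zeta\in X$ whose electron density matrices converge in trace norm to some $\gamma$. For $j\in\JJ$ put
\[
 p_j=\tr\gamma P_j,\qquad \Psi_\alpha(\tau)=e^{-i\alpha^2\tau H}\Psi_\alpha,\qquad \Psi_{\alpha,j}(\tau)=e^{-i\alpha^2\tau H}P_j\Psi_\alpha .
\]
Then the following holds as $\alpha\to\infty$, uniformly in $\tau\in[0,T]$.
\begin{itemize}
\item[(a)] For $j\in\JJ\setminus\{0\}$, $\Psi_{\alpha,j}(\tau)$ is concentrated at $z_j(\tau)$ and $(1-P_j(\tau))\Psi_{\alpha,j}(\tau)\to0$.
\item[(b)] $\Psi_{\alpha,0}(\tau)$ is concentrated at $z_0(\tau)=e^{-i\tau}\zeta$ and $\one(h_{z_0(\tau)}\le0)\Psi_{\alpha,0}(\tau)\to0$. Moreover, $\int_0^T\|\one(|x|\le R)\Psi_{\alpha,0}(\tau)\|^2d\tau\to0$ for every $R$.
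\end{itemize}
Suppose in addition that $\sum_{j\in\JJ}p_j=1$. Then:
\begin{itemize}
\item[(c)] For every $w\in L^2$ and every compact operator $B$ on $L^2$,
\begin{gather*}
 \big\langle\Psi_\alpha(\tau),e^{i\phi(w)/\alpha}\Psi_\alpha(\tau)\big\rangle\to\sum_{j\in\JJ}p_j\,e^{2i\Rea\sprod w{z_j(\tau)}},\\
 \int_0^T\Big|\sprod{\Psi_\alpha(\tau)}{(B\otimes1)\Psi_\alpha(\tau)}-\sum_{j\in\JJ\setminus\{0\}}p_j\tr BP_j(\tau)\Big|\,d\tau\to0 .
\end{gather*}
\item[(d)] If two of the $p_j$ are positive, then for all but finitely many $\tau\in[0,T]$ the family $\Psi_\alpha(\tau)$ is not concentrated at any field, even one that depends on $\alpha$.
\item[(e)] If $\Psi_\alpha=\psi\otimes W(\alpha\zeta)\Omega$ with $\psi\in H^1$, then the one-phonon density matrix, with kernel $\eps\sprod{\Psi_\alpha(\tau)}{a^*_{y'}a_y\Psi_\alpha(\tau)}$, converges in trace norm to $\sum_{j\in\JJ}p_j|z_j(\tau)\rangle\langle z_j(\tau)|$.
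\end{itemize}
\end{theorem}

\noindent\emph{Remark.} By Theorem~\ref{generic}, for generic $\zeta$ the condition $\sum p_j=1$ holds for all $\gamma$ and $T$. It also holds for all $T$ in two explicit cases. If $\zeta=0$, then $P_0=1$, and (e) says that the electron emits only $o(\alpha^2)$ phonons. If $\ph$ is the Pekar minimizer and $\zeta=-f_\ph$, then $z_1(\tau)=\zeta$, and $\psi$ may be any superposition of $\ph$ and a state of positive energy. With probability $|\sprod\ph\psi|^2$ the polaron then stays at rest. Otherwise the electron leaves and the empty well oscillates.

\begin{proof}
Part (a) follows from Proposition~\ref{bound} and Theorem~\ref{stable} with $J=\{0\}$. For (b) we apply Proposition~\ref{free} and Theorem~\ref{stable} to $\one(1/n\le h_\zeta\le n)\Psi_\alpha$. The squared distance of this vector from $P_0\Psi_\alpha$ converges to $p_0-\tr\gamma\one(1/n\le h_\zeta\le n)$, which is small for large $n$.

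(c), (d) Let $U_w=e^{i\phi(w)/\alpha}$. From $\|(U_w-1)\one(\NN\le\delta)\|\le2\|w\|(\delta+\eps)^{1/2}$ we see that
\begin{equation}\label{weyl}
 \big(U_w-e^{2i\Rea\sprod wz}\big)\Phi_\alpha\to0\quad\text{if $\Phi_\alpha$ is concentrated at }z,
\end{equation}
also when $z$ depends on $\alpha$. The vectors $\Psi_{\alpha,j}(\tau)$ are mutually orthogonal. For large $\alpha$, finitely many of them approximate $\Psi_\alpha(\tau)$ as well as we like. This gives the first limit in (c).

For $j\ne k$ the equation $z_j(\tau)=z_k(\tau)$ has only finitely many solutions. Indeed, at such a time $i(\dot z_j-\dot z_k)=f_{\ph_j}-f_{\ph_k}$, where $f_{\ph_0}:=0$, and this does not vanish. If it did, we would have $j,k\ge1$ and $\ph_j^2=\ph_k^2$. Then $\ph_j=\pm\ph_k\neq0$ on some ball, which forces $\lambda_j=\lambda_k$.

At all other times we can choose $w$ so that the phases in \eqref{weyl} for $z_j$ and $z_k$ are opposite. The first limit in (c) then has modulus less than one, and \eqref{weyl} gives (d). Since $U_w$ is unitary and commutes with $B\otimes 1$, we also get $\sprod{\Psi_{\alpha,j}}{(B\otimes1)\Psi_{\alpha,k}}\to0$ at these times. The diagonal terms are given by (a) and (b), because $B\one(|x|\le R)\to B$ in norm. The second limit in (c) follows by dominated convergence.

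(e) Let $b\Psi=(\alpha^{-1}a_y\Psi)_y\in L^2\otimes\HH$. The density matrix is $\tr_\HH|b\Psi\rangle\langle b\Psi|$, and $\|b\Psi-z\otimes\Psi\|=\|\NN_z^{1/2}\Psi\|$. By orthogonality it suffices to show that
\[
 b\Psi_\alpha(\tau)-\sum_jz_j(\tau)\otimes\Psi_{\alpha,j}(\tau)\to0 .
\]
This vector is linear in $\psi$. It is bounded by $C\|\psi\|_{H^1}$, by conservation of energy and the uniform bound on the $z_j$. So we may assume that $\psi=P_j\psi\in H^2$ for a single $j$. We must then show that $\|\NN_z^{1/2}\Psi_\alpha(\tau)\|\to0$ for $z=z_j(\tau)$.

Let $\theta$ be smooth, with values in $[0,1]$, equal to $0$ on $[0,\delta]$ and to $1$ on $[2\delta,\infty)$. Then
\[
 \|\NN_z^{1/2}\Psi\|\le\sqrt{2\delta}\,\|\Psi\|+C\|\theta(\NN_z)\Psi\|_+ .
\]
Let $S_M=M(H+c+M)^{-1}$ with a large fixed $c$. For fixed $M$, Lemma~\ref{forms}(c) shows that $[\theta(\NN_z),S_M]=O(\eps)$ as a map $\HH\to\QQ$. By concentration, $\theta(\NN_z)S_M\Psi_\alpha(\tau)\to0$ in $\QQ$. Next,
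\[
 (H+c)\Psi_\alpha=W(\alpha\zeta)\big(h_\zeta+\|\zeta\|^2+c+\alpha^{-1}a^*(G+\zeta)\big)\psi\otimes\Omega
\]
is the sum of a bounded vector in $\HH$ and a term of order $1/\alpha$ in $\QQ'$. Hence
\[
 \|(1-S_M)\Psi_\alpha(\tau)\|_+\le C\|(H+c)^{1/2}(H+c+M)^{-1}(H+c)\Psi_\alpha\|\le C(M^{-1/2}+\alpha^{-1}).
\]
Let $\alpha\to\infty$, then $M\to\infty$, then $\delta\to0$.
\end{proof}

The fields of two branches differ macroscopically only at times of order $\alpha^2$. Their coherent states become distinguishable much earlier.

\begin{theorem}\label{deco}
Let $\zeta\in X$, and let $\psi$ be a unit vector orthogonal to the kernel and to all degenerate eigenspaces of $h_\zeta$. Then \eqref{in:deco} holds for all $s\ge0$ and all $j,k\ge1$ with $\zeta\in O_j\cap O_k$. If $p_jp_k>0$ for some such $j\ne k$, then for each $s>0$ the distance of $\Psi_{s\alpha}$ from the set of all product states stays bounded away from zero as $\alpha\to\infty$.
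\end{theorem}

\begin{proof}
We first show that, for $\tau=s/\alpha$ and up to a phase,
\begin{equation}\label{norm}
 e^{-i\alpha^2\tau H}\big(\ph_j(\zeta)\otimes W(\alpha\zeta)\Omega\big)=\ph_j(\zeta)\otimes W(\alpha z_j(\tau))\Omega+o(1).
\end{equation}
This is a version of the gap argument of \cite{G,LRSS}. We use the $j$th channel on a short time interval. Let $\ph=\ph_j(z_j(\tau))$, let $R:H^{-1}\to H^1$ be the reduced resolvent of $h_z$ at $\lambda$, and put
\[
 \Phi=\ph\otimes\Omega-\Phi_1,\qquad\Phi_1=RA^*(\ph\otimes\Omega).
\]
The one-phonon vector $\Phi_1$ and its derivative are $O(1/\alpha)$ in $H^1$. Since $P_j(\tau)A^*(\ph\otimes\Omega)=0$, we have $K\Phi=-(\NN+A+A^*)\Phi_1$. This is $O(\eps)$ in $\QQ'$, by Lemma~\ref{forms}(a).

Let $\Xi$ be given by \eqref{Xi} with $\Xi(0)=\ph_j(\zeta)\otimes\Omega$, with the phase changed so that $i\eps\dot\Xi=K\Xi$. By conservation of energy $\|\Xi\|_+\le C$. Therefore
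\[
 \frac d{d\tau}\sprod\Xi\Phi=\frac i\eps\sprod\Xi{K\Phi}+\sprod\Xi{\dot\Phi}=O(1).
\]
It follows that $\|\Xi-\ph\otimes\Omega\|^2\le C(\tau+1/\alpha)$, which implies \eqref{norm}.

Now expand $\psi$ in the spectral subspaces of $h_\zeta$. By Theorem~\ref{main}(b) and the continuity of eigenprojections, $P_j\Psi_{\alpha,0}(s/\alpha)\to0$. By \eqref{norm}, applied to each bound component, $P_j\Psi_{s\alpha}$ equals $\sqrt{p_j}\,\ph_j(\zeta)\otimes W(\alpha z_j(s/\alpha))\Omega+o(1)$ up to a phase. Formula \eqref{in:deco} follows, because
\[
 |\sprod{W(f)\Omega}{W(f')\Omega}|=e^{-\|f-f'\|^2/2},\qquad \alpha(z_j-z_k)(s/\alpha)\to-is(f_{\ph_j}-f_{\ph_k}).
\]
If $p_jp_k>0$ and $s>0$, the $2\times2$ minor of $\gamma_{s\alpha}$ formed with $\ph_j,\ph_k$ has a positive limit. For a product state this minor vanishes.
\end{proof}

\section{Extension to all times}\label{sec:all}

A branch ends if its eigenvalue reaches zero or meets another eigenvalue. We show that generically neither happens.

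Degeneracy has codimension two, by the rule of von Neumann and Wigner; see \cite{Te}. In finite dimensions Liouville's theorem then implies that almost no trajectory meets it. Our phase space has infinite dimension. As in \cite{Cr}, we replace Lebesgue measure by a product measure that the flow changes in a controlled way.

\begin{theorem}\label{generic}
There is a dense $G_\delta$ set of $\zeta\in X$ such that $\ker h_\zeta=\{0\}$ and, for every $j\ge1$, $\zeta\in O_j$ and $z_j$ exists on $[0,\infty)$. For these $\zeta$, the limits \eqref{in:main} and \eqref{in:deco} hold for every unit vector $\psi\in L^2$.
\end{theorem}

\begin{proof}
The last sentence follows from the first and from Theorems~\ref{main} and~\ref{deco}.

Consider the set of $\zeta$ for which $h_\zeta u=0$ has a solution with $\|u\|\le1$ and $\|u\|_{L^2(B_n(0))}\ge1/2$. It is closed, by Rellich's theorem. To see that it has no interior, take $w$ with $V_w>0$ as in the proof of Theorem~\ref{stable}. If $h_{\zeta+tw}u_t=0$, then the vectors $V_w^{1/2}u_t$ for different real $t$ are orthogonal. So the kernel is nontrivial for at most countably many $t$.

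Now fix $j,T\in\mathbb N$. The set of $\zeta\in X\cap O_j$ for which $z_j$ exists on $[0,T]$ is open. By Baire's theorem it remains to show that it is dense.

\emph{Step 1: the eigenvalue does not reach zero.} Let $u\in C_c^\infty(\{1<|x|<2\})$ be normalized, let $u_l=2^{-3l/2}u(2^{-l}\cdot)$, and put $\ell_l(\zeta)=2^l\sprod{f_{u_l}}\zeta$ for $l\ge1$. Testing with $\br y^{-\sigma}\one(|y|\le2^l)$ shows that $\|\ell_l\|_{X^*}\ge c\,2^{(2-\sigma)l}\to\infty$. On the dense set of compactly supported $\zeta$ we have $\ell_l(\zeta)\to0$. Hence, for every open disc in $\C$, the $\zeta$ with some $\ell_l(\zeta)$ in that disc form an open dense set. By Baire's theorem, $\{\ell_l(\zeta)\}_l$ is dense in $\C$ for a dense set of $\zeta$.

For every unit vector $\ph$ we have $0\le\sprod{f_{u_l}}{f_\ph}\le C2^{-l}$. So Duhamel's formula for \eqref{branch} gives
\[
 2^l\sprod{u_l}{h_{z_j(\tau)}u_l}\le2\Rea\big(e^{-i\tau}\ell_l(\zeta)\big)+C_1(1+T)\qquad(\tau\le T),
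\]
also at an end point of the branch. Here $C_1$ depends only on $u$. Let $\mathcal U$ be the set of $\zeta\in X$ such that, for each $\tau\in[0,T]$, the right side is negative for at least $j$ indices $l$. It is dense by the above, and open because $[0,T]$ is compact. The $u_l$ have disjoint supports. Thus, for $\zeta\in\mathcal U$, $\lambda_j$ is negative at $\zeta$ and on the closure of the branch up to time $T$.

It now suffices to find, in each open ball in $\mathcal U$, a point $\zeta$ outside
\[
 \Sigma=\{z\in L^2:\lambda_j(z)<0\text{ is degenerate}\}
\]
whose branch does not converge to a point of $\Sigma$ at a time $\tau_*\le T$.

\emph{Step 2: a random field.} With $\vartheta$ as in the proof of Lemma~\ref{transfer}, and for $\iota=(m,k)\in\Z^3\times\Z^3$, let
\[
 b_\iota(x)=(2\pi)^{-3/2}\vartheta(x-m)(\cos k\cdot x+\sin k\cdot x),\qquad c_\iota=\br m^{-6}\br k^{-1}.
\]
By Fourier expansion, $\rho=\sum\sprod{b_\iota}\rho b_\iota$ for $\rho\in L^2_{\rm loc}$. For a sequence $q=(q_\iota)$ put $Sq=\sum q_\iota\,v*b_\iota$ and $|q|_c=\sum|q_\iota|/c_\iota$. If $\rho$ is supported in $m+[-1,1]^3$, then $\|v*\rho\|_{L^2(Q_{m'})}\le C\br{m-m'}^{-2}\|\rho\|_{H^{-1}}$. Hence
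\begin{equation}\label{synth}
 \|Sq\|_X\le C\sum_m\br m^2\Big(\sum_k\br k^{-2}|q_{m,k}|^2\Big)^{1/2}\le C\sum_\iota\br m^{-4}\br k^{-2}\frac{|q_\iota|}{c_\iota}.
\end{equation}

For $z\in O_j$ let $\varrho(z)$ be the real sequence $\sprod{b_\iota}{\ph_j(z)^2}$, so that $S\varrho(z)=f_{\ph_j(z)}$. The Cauchy--Schwarz inequality in $k$ and in $m$ gives
\[
 |\varrho(z)|_c\le C\|\br x^8\ph_j(z)^2\|_{H^3}\le C\|\br x^4\ph_j(z)\|_{H^3}^2 .
\]
Let $O^M$ be the interior in $L^2$ of $\{z\in O_j:|\varrho(z)|_c\le M\}$. By Lemma~\ref{agmon} and compactness, a branch that converges to a point of $\Sigma$ stays in some $O^M$ until it ends.

Let $\zeta_*$ be the center of the given ball. Let $q_\iota$ be independent complex random variables with densities proportional to $\exp(-|q_\iota|/(\delta c_\iota))$, and let $\zeta=\zeta_*+Sq$. By the first inequality in \eqref{synth}, $\mathbb E\|Sq\|_X\le C\delta$. For small $\delta$, the field $\zeta$ lies in the ball with positive probability.

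\emph{Step 3: a Liouville inequality.} Let $\tau_M$ be the minimum of $T$ and the exit time of $z_j$ from $O^M$, with $\tau_M=0$ if $\zeta\notin O^M$. We claim that for every lower semicontinuous $\Theta:L^2\to[0,\infty]$,
\begin{equation}\label{liouville}
 \mathbb E\big[\one(\tau<\tau_M)\,\Theta(z_j(\tau))\big]\le e^{MT/\delta}\,\mathbb E\,\Theta(e^{-i\tau}\zeta).
\end{equation}
Write $z=e^{-i\tau}(\zeta_*+Sq)$. As long as $z\in O^M$, let $q$ evolve by
\[
 \dot q_\iota=-ie^{i\tau}\varrho_\iota(z)\quad\text{if }|m|,|k|\le n,\qquad \dot q_\iota=0\quad\text{otherwise}.
\]
For fixed values of the frozen coordinates this is a smooth finite-dimensional system. Its vector field depends only on $\Rea(e^{-i\tau}q)$ and has components only along $\Ima(e^{-i\tau}q)$. So it is divergence free, and its flow preserves Lebesgue measure. Since $|\dot q|_c\le M$, the probability density changes along a trajectory by at most the factor $e^{MT/\delta}$. This proves \eqref{liouville} for the truncated flow.

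By \eqref{synth}, the corresponding $z$ solves \eqref{branch} up to an error of norm at most $CMn^{-2}$. If $\tau<\tau_M$, Gronwall's lemma shows that for large $n$ it stays in $O^M$ up to time $\tau$, and that it converges to $z_j(\tau)$. Fatou's lemma gives \eqref{liouville}.

\emph{Step 4: the degenerate set.} For $a\le j\le b$ with $a<b$, let $\Sigma_{ab}\subset\Sigma$ be the set where exactly $\lambda_a,\dots,\lambda_b$ are equal to $\lambda_j$. Near a point $\hat z\in\Sigma_{ab}$, the spectral subspace of these eigenvalues has a real orthonormal basis $e_a(z),\dots,e_b(z)$ that depends smoothly on $z$. The map
\[
 \Gamma(z)=\big(\sprod{e_a}{h_ze_a}-\sprod{e_b}{h_ze_b},\ 2\sprod{e_a}{h_ze_b}\big)\in\R^2
\]
vanishes on $\Sigma_{ab}$. Its derivative at $\hat z$ in the direction $v*b_\iota$ has the components $\sprod{b_\iota}{|x|^{-1}*\rho_i}$, where $\rho_1=e_a^2-e_b^2$ and $\rho_2=2e_ae_b$.

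Any nontrivial real combination of $\rho_1$ and $\rho_2$ is a product of two nonzero continuous eigenfunctions. For potentials in $L^{3/2}_{\rm loc}$ an eigenfunction cannot vanish on an open set \cite{JK}. So $\rho_1$ and $\rho_2$ are linearly independent, and there are $\iota_1,\iota_2$ such that $d\Gamma(\hat z)$ is invertible on the real plane spanned by $v*b_{\iota_1}$ and $v*b_{\iota_2}$. On a small open ball $\BB\subset L^2$ around $\hat z$, the map $\Gamma$ is then Lipschitz, and it is uniformly bi-Lipschitz on the slices of $\BB$ parallel to this plane. Since $L^2$ is separable, countably many such pairs $(\BB,\Gamma)$ cover $\Sigma$ by the sets $\{z\in\BB:\Gamma(z)=0\}$.

For each pair let $\Theta=\one_\BB/|\Gamma|$, which is lower semicontinuous. Its integrals over the slices are uniformly bounded, because $1/|x|$ is locally integrable in $\R^2$. The law of $q$ is invariant under multiplication by $e^{-i\tau}$. We integrate first over $\Rea q_{\iota_1}$ and $\Rea q_{\iota_2}$, using $|q_\iota|\ge|\Ima q_\iota|$ in these two densities, and we find
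\[
 \sup_\tau\mathbb E\,\Theta(e^{-i\tau}\zeta)<\infty .
\]
Hence almost surely $\zeta\notin\Sigma$ and, by \eqref{liouville}, $\int_0^{\tau_M}\Theta(z_j(\tau))\,d\tau<\infty$ for all $M\in\mathbb N$ and all pairs.

Suppose that such a branch converged to a point of $\Sigma$ at a time $\tau_*\le T$. Then $\tau_M=\tau_*$ for some $M$. Since $z_j$ is Lipschitz, one of the pairs would give $\Theta(z_j(\tau))\ge c/(\tau_*-\tau)$ near $\tau_*$, with $c>0$. This is not integrable, a contradiction.
\end{proof}

\appendix
\section{Technical tools}

The first lemma is due to Frank and Schlein \cite{FS}; see also \cite[Lemma A.2]{G}.

\begin{lemma}\label{FSlemma}
Let $G^\Lambda$ be the part of $G$ with phonon momenta $|k|>\Lambda\ge0$. Then
\[
 \|(N+1)^{-1/2}a(G^\Lambda)\Psi\|\le C(1+\Lambda)^{-1/4}\|\Psi\|_{H^1}.
\]
\end{lemma}

\begin{proof}
In momentum space, $(a(G^\Lambda)\Psi)(p)=\int_{|k|>\Lambda}(2\pi|k|)^{-1}a_k\Psi(p-k)\,dk$. By the Cauchy--Schwarz inequality, $\|a(G^\Lambda)\Psi\|^2\le c_\Lambda\|N^{1/2}\Psi\|_{H^1}^2$ with
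\[
 c_\Lambda=\sup_p\int_{|k|>\Lambda}\frac{dk}{4\pi^2|k|^2\br{p-k}^2}\le C(1+\Lambda)^{-1/2}.
\]
Apply this in each sector of fixed phonon number.
\end{proof}

\begin{lemma}\label{forms}
Let $z,f\in L^2$ and $\lambda\in\R$ range over bounded sets. Let $A=\alpha^{-1}a(G-f)$ and $K=h_z-\lambda+\NN+A+A^*$.
\begin{itemize}
\item[(a)] $|\sprod\Phi{A\Psi}|\le C\|(\NN+\eps)^{1/2}\Phi\|\|\Psi\|_{H^1}$.
\item[(b)] For large $c$, $\frac12\|\Psi\|_+^2\le\sprod\Psi{(K+c)\Psi}\le C\|\Psi\|_+^2$.
\item[(c)] Let $\theta$ be real and bounded with Lipschitz constant $\ell$, and let $\theta_\eps=(\theta(\cdot+\eps)-\theta)/\eps$. Then $[A,\theta(\NN)]=\eps\theta_\eps(\NN)A$. The commutators of $\theta(\NN)$ with $A$, $A^*$, $\alpha^{-1}\phi(f)$ and $K$ are $O(\eps\ell)$ as maps $\QQ\to\QQ'$. The commutator with $(K+c)^{-1}$ is $O(\eps\ell)$ as a map $\QQ'\to\QQ$.
\end{itemize}
The choice $f=-z$, $\lambda=-\|z\|^2$ gives $K=W(\alpha z)^*HW(\alpha z)$.
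\end{lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{FSlemma} with $\Lambda=0$. The same lemma gives
\[
 |\sprod\Psi{A\Psi}|\le C\Lambda^{-1/4}\|\Psi\|_+^2+C_\Lambda\|\Psi\|\|\Psi\|_+ ,
\]
and with \eqref{basic} this implies (b). Part (c) follows from $A\theta(\NN)=\theta(\NN+\eps)A$, from (a), and from the resolvent identity.
\end{proof}

\begin{lemma}\label{coherent}
Let $\hh\subset L^2$ have finite dimension $d$, and write $\FF=\FF(\hh)\otimes\FF(\hh^\perp)$. The transform
\[
 (U\Phi)(\xi)=(\alpha^2/\pi)^{d/2}\sprod{W(\alpha\xi)\Omega}{\Phi}_{\FF(\hh)}
\]
is an isometry from $\FF$ into $L^2(\hh;\FF(\hh^\perp))$. For $w\in\hh$ and $b=\alpha^{-1}a(w)$,
\[
 Ub^*=\sprod\xi wU,\qquad \|(Ub-\sprod w\xi U)\Phi\|=\alpha^{-1}\|w\|\|\Phi\|.
\]
If $\beta'<r^2$ and $\Phi=\one(\NN\le\beta')\Phi$, then
\[
 \int_{\|\xi\|>r}(1+\|\xi\|)\|(U\Phi)(\xi)\|^2d\xi\le o(1)\|\Phi\|^2\qquad(\alpha\to\infty),
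\]
where $o(1)$ depends only on $\alpha$, $d$, $\beta'$ and $r$.
\end{lemma}

\begin{proof}
The isometry and the first identity are the standard properties of coherent states. Expanding the square in the second identity gives $\|b^*\Phi\|^2-\|b\Phi\|^2=\eps\|w\|^2\|\Phi\|^2$.

If $\Phi$ has exactly $k$ phonons in $\hh$, then $U\Phi$ is $e^{-\alpha^2\|\xi\|^2/2}$ times a homogeneous polynomial of degree $k$ in $\bar\xi$. Different degrees are orthogonal on spheres. So for a unit vector $\Phi$, the law of $\alpha^2\|\xi\|^2$ under $\|U\Phi\|^2d\xi$ is a mixture of Gamma distributions, each with mean and variance $k+d$ for some $k\le\alpha^2\beta'$. The last claim follows from Chebyshev's inequality.
\end{proof}

\begin{lemma}\label{decay}
If $z\in X$, then $\|\nabla V_z\|_{L^2(Q_m)}\le C\|z\|_X\br m^{-3/2}$, and $h_z$ has no positive eigenvalue.
\end{lemma}

\begin{proof}
The map $\Rea z\mapsto\nabla V_z$ is bounded on $L^2$, and its kernel is $O(|x-y|^{-3})$ off the diagonal. Hence
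\[
 \|\nabla V_z\|_{L^2(Q_m)}\le C\|z\|_X\sum_{m'}\br{m-m'}^{-3}\br{m'}^{-\sigma}\le C\|z\|_X\br m^{-\sigma}\log(2+|m|).
\]
In particular the $L^2(Q_m)$ norms of $V_z$ and $x\cdot\nabla V_z$ tend to zero, so both functions are $\Delta$-compact. By the theorem of Froese and Herbst, $-\Delta+V$ has no positive eigenvalue if $V$ and $x\cdot\nabla V$ are $\Delta$-compact; see \cite{FH} and \cite[Section 4.4]{CFKS}.
\end{proof}

\begin{lemma}\label{agmon}
If $\lambda_j(\hat z)<0$, then $\|\br x^4\ph_j(z)\|_{H^3}$ is bounded for $z\in O_j$ in some $L^2$-neighborhood of $\hat z$.
\end{lemma}

\begin{proof}
Near $\hat z$ we have $\lambda=\lambda_j(z)\le-4\kappa^2$ for some $\kappa>0$. We can also write $V_z=V'+V''$, where $V'$ is a fixed bounded function of compact support and $\|V''\|_6$ is so small that $-\frac12\Delta+V''\ge-\kappa^2$. For $\ph=\ph_j(z)$ and $w=e^{\kappa\min(|x|,n)}$,
\[
 \sprod{w\ph}{(h_z-\lambda)w\ph}=\|(\nabla w)\ph\|^2\le\kappa^2\|w\ph\|^2 .
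\]
It follows that $\|w\ph\|_{H^1}\le C$ uniformly in $n$. So $u=\br x^4\ph$ is bounded in $H^1$. It satisfies $-\Delta u=(\lambda-V_z)u+Lu$, where $L$ is a first-order operator whose coefficients are bounded together with their derivatives. By \eqref{basic}, $V_z$ maps $H^1$ to $L^2$ and $H^2$ to $H^1$. Hence $u$ is bounded in $H^2$, and then in $H^3$.
\end{proof}

\end{document}
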